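\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Co}[Th]{Corollary}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lm}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\err}{\mathfrak{e}}
\newenvironment{pf}{\noindent{\bf Proof.}}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Regularity of Obstruction-Flat Metrics\\ in the Critical Sobolev Class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} {\it We consider Riemannian metrics in even dimension $n\ge4$ whose Fefferman--Graham obstruction tensor vanishes. These are the critical points of the total Q-curvature. The equation has order $n$, and it makes sense for uniformly elliptic metrics of class $W^{n/2,2}$, which need not be continuous. We prove that every such weak solution is conformal, in a quasiconformal chart, to a real-analytic metric. For $n\ge6$, regularity was known for metrics of class $C^r$ with $r>n-1$. We also obtain analyticity, in a bi-Lipschitz chart, for the critical points of scale-invariant energies such as $\int|\nabla^{n/2-2}\Rm|^2$. The proof turns the equation into a conservation law for a pseudotensor, to which an inequality of Bourgain--Brezis type applies. A global version on closed manifolds and a removable singularity theorem follow.}

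\section{Introduction and Main Results}

A curvature equation for a Riemannian metric is invariant under changes of coordinates, so a solution can only be expected to be regular in a well-chosen chart. The model result is that of DeTurck and Kazdan \cite{DK}: Einstein metrics are real-analytic in harmonic coordinates. In conformal geometry one must also choose a conformal factor. The basic example is the Weyl energy $\int|W|^2$ in dimension four, whose critical points are the Bach-flat metrics \cite{TV}.

In any even dimension $n=2m\ge4$, the role of the Weyl energy is played by the integral of Branson's Q-curvature \cite{Bra}. This conformal invariant is, up to a constant, the logarithmic coefficient in the volume expansion of a Poincar\'e--Einstein manifold. Graham and Hirachi \cite{GH} proved that its gradient is a nonzero multiple of the {\it ambient obstruction tensor} $\Ob$ of Fefferman and Graham \cite{FG}, which reduces to the Bach tensor when $n=4$. It is a symmetric natural tensor of the form
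\begin{equation}\label{obs}
\Ob_{ij}=\Delta^{m-2}\big(\Delta P_{ij}-\nabla_i\nabla_j\tr P\big)+\text{terms at least quadratic in the curvature},
\end{equation}
where $P=\frac1{n-2}\big(\Ric-\frac{R}{2(n-1)}g\big)$, and it obeys
\begin{equation}\label{cov}
\Ob^j_i(e^{2u}g)=e^{-nu}\,\Ob^j_i(g)\:;
\end{equation}
see \cite[Theorem 2.1]{GH}. Metrics with $\Ob=0$ are called {\it obstruction-flat}. They include all conformally Einstein metrics.

\medskip
The energy involves $m$ derivatives of the metric, so its natural domain is $W^{m,2}$. The known regularity theorems ask for more. Liimatainen and Salo \cite{LS2} proved that an obstruction-flat metric of class $C^r$, $r>n-1$, is conformal to a smooth one in $n$-harmonic coordinates. Lassas and Liimatainen \cite{LL} obtained analyticity under the same hypothesis. To our knowledge, these remain the best results for $n\ge6$. In dimension four, Avalos, Cogo and Royo Abrego \cite{ACR} recently proved that a Bach-flat metric of class $W^{2,q}$, $q>2$, on a compact manifold is smooth up to a conformal factor and a diffeomorphism. In all these works the metric is H\"older continuous from the start.

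For submanifolds, the corresponding problem has been solved in the energy class. Rivi\`ere \cite{Riv} treated Willmore surfaces by means of conservation laws. Four-dimensional energies were treated by Bernard \cite{Ber} and by Bernard, Lan, Martino and Rivi\`ere \cite{BLMR}, and all even dimensions by Lan \cite{Lan}. Two features of that setting are not available for abstract metrics. The conservation laws there come from the symmetries of the ambient space. In addition, the Gauss equation makes the curvature tensor quadratic in the second fundamental form, and this is what allows Martino and Rivi\`ere \cite{MR} to construct harmonic coordinates in which the metric is continuous, before any equation is used.

\medskip
In this paper we solve the intrinsic problem in the energy class, in every even dimension. We work with the equations
\begin{equation}\label{eq}
E_{ij}:=\Delta^{m-2}\Big(\Delta\Ric_{ij}-\big(\tfrac12-\mu\big)\nabla_i\nabla_jR-\mu\,\Delta R\,g_{ij}\Big)+Q_{ij}=0\:.
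\end{equation}
Here $\mu\in\R$, and $Q$ is any symmetric natural tensor of weight $n$ each of whose terms has at least two curvature factors (see Section~\ref{nota} for the terminology). By (\ref{obs}), the tensor $(n-2)\Ob$ has this form with $\mu=\frac1{2(n-1)}$. The Euler--Lagrange equation of $\int|\nabla^{m-2}\Rm|^2$ has this form with $\mu=0$. That of
\begin{equation}\label{func}
\int\Big(|\nabla^{m-2}\Ric|^2+c\,|\nabla^{m-2}R|^2+\mathcal P\Big)\,d\mathrm{vol}_g\:,
\end{equation}
with $\mathcal P$ a natural scalar of weight $n$ which is at least cubic in the curvature, has this form with $\mu=-\frac12-2c$.

\subsection{Regularity of weak solutions}

We call a metric $g$ on an open set $\Omega\subset\R^n$ {\it admissible} if
$$
g\in W^{m,2}_\loc(\Omega)\qquad\text{and}\qquad g,\,g^{-1}\in L^\infty_\loc(\Omega)\:.
$$
By the Sobolev embedding theorem, $\p^jg\in L^{n/j}_\loc$ for $1\le j\le m$.

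In each term of $E$, at most one factor carries more than $m-2$ derivatives of the curvature. Integrating the excess by parts, we obtain for smooth $g$ and every compactly supported field of endomorphisms $h$
\begin{equation}\label{weak}
\int E^j_i\,h^i_j\,d\mathrm{vol}_g=\sum_{k=0}^m\int\langle A_k,\nabla^kh\rangle\,d\mathrm{vol}_g\:,
\end{equation}
where $A_k$ is a natural tensor of weight $n-k$ involving only $\Rm,\dots,\nabla^{m-2}\Rm$. By H\"older's inequality, the right-hand side converges for every admissible $g$. We say that $g$ is a {\it weak solution} of (\ref{eq}) if it vanishes for all $h\in C_c^\infty$.

Mollifying $g$ shows that this notion does not depend on how the integration by parts is done. It also shows that the weak solutions of the Euler--Lagrange equations above are exactly the admissible critical points of the corresponding energies, once these are integrated by parts in the same way.

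\begin{Th}\label{Thob}
Let $n=2m\ge4$, and let $g$ be an admissible weak solution of $\Ob=0$ on $\Omega\subset\R^n$. Every point of $\Omega$ has a neighbourhood $\Omega'$ on which there exist a function $u\in W^{m,2}(\Omega')$ and a quasiconformal homeomorphism $y:\Omega'\to V\subset\R^n$ such that
$$
e^{2u}g=y^*\gamma\qquad\text{almost everywhere},
$$
where $\gamma$ is a real-analytic, scalar-flat, obstruction-flat metric on $V$. The coordinates of $V$ are harmonic for $\gamma$.
\end{Th}

\begin{Th}\label{Thgen}
Let $n=2m\ge4$, and let $g$ be an admissible weak solution of (\ref{eq}) on $\Omega\subset\R^n$, with $\mu\ne\frac1{2(n-1)}$. Every point of $\Omega$ has a neighbourhood $\Omega'$ on which there exists a bi-Lipschitz map $y:\Omega'\to V\subset\R^n$ of class $W^{m+1,2}$ such that $g=y^*\gamma$, where $\gamma$ is a real-analytic solution of (\ref{eq}) in harmonic coordinates.
\end{Th}

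Theorem~\ref{Thgen} covers (\ref{func}) for all $c\ne-\frac n{4(n-1)}$. It does not require (\ref{eq}) to be variational.

\medskip
The difficulty lies in terms such as $\nabla^{m-2}\Rm*\nabla^{m-2}\Rm$, which are merely integrable. Since $L^1$ does not embed in $W^{-m,2}$, they cannot be treated as perturbations. Elliptic systems with this kind of growth can have bounded discontinuous solutions \cite{Fre}. What rules this out here is the Bianchi identity. It allows us to rewrite (\ref{eq}), in arbitrary coordinates, as
$$
\p_kU^{kj}_i=t^j_i\qquad\text{with}\qquad U^{kj}_i=-U^{jk}_i\:,
$$
where $U$ carries the principal part and $t$ is at least quadratic in the derivatives of the metric. This is the analogue of Freud's superpotential for the Einstein pseudotensor \cite{Freud}. It gives the conservation law $\p_jt^j_i=0$.

Now a {\it divergence-free} field in $L^1+W^{-m,2}$ does belong to $W^{-m,2}$. This is a Hilbertian form, due to Maz'ya \cite{Maz} (see also Mironescu \cite{Mir}), of the inequalities of Bourgain and Brezis \cite{BB}. The possibility of applying such an inequality to a Noether current is noted in the appendix of \cite{Ber}. From it we deduce a Morrey decay for the curvature, without changing coordinates.

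Only then do we build the chart. As in \cite{LL}, it is harmonic for a scalar-flat metric in the conformal class. The conformal factor may be unbounded, so we solve for the normalised coframe $e^{-u}dy$ in place of $y$. The decay of the curvature shows that this coframe is bounded and invertible. The last step, from Morrey decay to smoothness through a theorem of Adams \cite{Ada}, follows the same route as \cite{Ber,Lan}.

\subsection{Closed manifolds and removable singularities}

The local charts can be assembled into a single homeomorphism. The result extends the theorem of \cite{ACR} quoted above to the endpoint exponent and to all even dimensions.

\begin{Th}\label{Thglob}
Let $M$ be a closed smooth manifold of dimension $n=2m\ge4$, and let $g$ be an admissible weak solution of $\Ob=0$ on $M$. There exist $u\in W^{m,2}(M)$, a quasiconformal homeomorphism $\Phi:M\to M$ and a smooth obstruction-flat metric $\gamma$ on $M$ such that $e^{2u}g=\Phi^*\gamma$.

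If instead $g$ is a weak solution of (\ref{eq}) with $\mu\ne\frac1{2(n-1)}$, then $g=\Phi^*\gamma$ with $\Phi$ bi-Lipschitz and $\gamma$ a smooth solution.
\end{Th}

\begin{Co}\label{Corem}
Let $g$ be admissible on $\Omega$, and let $K\subset\Omega$ be a compact set of zero $W^{m,2}$-capacity, for instance a finite set. If $g$ is a weak solution of (\ref{eq}) on $\Omega\setminus K$, then it is a weak solution on $\Omega$. In particular, Theorems~\ref{Thob} and~\ref{Thgen} apply at the points of $K$.
\end{Co}

Ache and Viaclovsky \cite{AV} removed isolated singularities of obstruction-flat metrics of constant scalar curvature, assuming $g=\delta+o(1)$ and $\p^jg=o(|x|^{-j})$. Neither result contains the other. They do not assume finite energy, while we assume neither continuity nor a gauge condition.

\medskip
Two examples show that the statements are sharp.

First, the exponent $2$ in Corollary~\ref{Corem} cannot be lowered when $n\ge6$. The sphere $S^{n-1}$ carries an Einstein metric $g_0$ with $\Ric=(n-2)g_0$ which is not round \cite{Jen,BGK}. The cone $dr^2+r^2g_0$ is a uniformly elliptic metric on $\R^n$, and it lies in $W^{m,p}_\loc$ for every $p<2$. Away from the origin it is Ricci-flat, hence obstruction-flat. Yet the conformal invariant $\int|W|^{n/2}$ diverges at the origin, so no chart as in Theorem~\ref{Thob} exists there.

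Second, the chart in Theorem~\ref{Thob} cannot in general be bi-Lipschitz. Let $\ell=\log(1/|x|)$ and $y=x/\ell$. The metric $\ell^2y^*\delta$ is admissible near the origin, and it is a weak solution by Corollary~\ref{Corem}. Any chart as in Theorem~\ref{Thob} differs from $y$ by a smooth conformal diffeomorphism (see Section~\ref{secglob}), and $y$ is not bi-Lipschitz.

\section{Proofs of Main Theorems}

\subsection{Regularity: proof of Theorems~\ref{Thob} and~\ref{Thgen}}

We use the spaces $X_w$ of Section~\ref{spaces}. For $1\le w\le n$, the space $X_w$ is $W^{m-w,2}$ with a scale-invariant norm, and $X_0=W^{m,2}\cap L^\infty$. Differentiation raises $w$ by one, and weights add under multiplication. The one exception is that a product of weight $n$ lies only in $X_*=L^1+X_n$.

The statements are local, so we may assume $\Lambda^{-1}\delta\le g\le\Lambda\delta$. Constants in $\lesssim$ depend on $n$, $\Lambda$ and the equation. We write
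$$
Lv=\p_i(g^{ij}\p_jv)\:,
$$
and we let $L$ act on tensors componentwise.

\medskip
To accommodate an unbounded conformal factor, we consider pairs $z=(g,u)$ with $g$ admissible and $u\in W^{m,2}_\loc$. The Christoffel symbols of $\hat g=e^{2u}g$ are
$$
\Gamma^k_{ij}=\Gamma^k_{ij}(g)+\delta^k_i\p_ju+\delta^k_j\p_iu-g_{ij}g^{kl}\p_lu\:.
$$
They contain no exponential, and they lie locally in $X_1$. Until the chart is constructed, $\nabla$, the $(1,3)$-tensor $\Rm$ and $\Ric_{ij}$ refer to this connection. We set
$$
R=g^{ij}\Ric_{ij}\:,\qquad S^j_i=g^{jk}\Ric_{ki}-\mu R\,\delta^j_i\:,\qquad E^j_i(z)=e^{nu}E^j_i(\hat g)\:.
$$
For smooth $z$, these are polynomials in the derivatives of $z$, with coefficients depending smoothly on $g$. By Lemma~\ref{prod} they are defined for every pair, with $\Rm\in X_2$ and $E(z)\in X_*$ locally. By the same lemma, every identity of weight at most $n$ which holds for smooth $z$ holds for every pair. In particular, (\ref{weak}) becomes
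\begin{equation}\label{weak2}
\big\langle E^j_i(z),\,h^i_j\sqrt{\det g}\,\big\rangle=\sum_{k=0}^m\int\langle A_k(\hat g),\nabla^kh\rangle_{\hat g}\,d\mathrm{vol}_{\hat g}
\end{equation}
for all compactly supported $h\in X_0$. The powers of $e^u$ cancel in each integrand. Thus $g$ is a weak solution if and only if $E(g,0)=0$.

\medskip
\noindent{\bf Normalisation.} Fix a point, which we take as the origin, and a small $\eps>0$. After a dilation, $\|\p z\|_{X_1(B_2)}$ is as small as we wish. Subtract from $u$ its mean over $B_2$, and let $g_0$ be the mean of $g$ over $B_2$. Then replace $z$ by $\chi z+(1-\chi)(g_0,0)$, where $\chi\in C_c^\infty(B_2,[0,1])$ equals $1$ on $B_1$. This preserves $\Lambda$. By Poincar\'e's inequality we may therefore assume that $z$ is defined on $\R^n$, with
\begin{equation}\label{norm}
z=(g_0,0)\ \text{ outside }B_2\:,\qquad\|\p z\|_{X_1(\R^n)}\le\eps\:,\qquad E(z)=0\ \text{ on }B_1\:.
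\end{equation}

For Theorem~\ref{Thgen} we take $u=0$ throughout.

For Theorem~\ref{Thob} we normalise $(g,0)$ and then look for $u$ with $R=0$, that is,
$$
Lu=\frac{R(g)}{2(n-1)}-g^{ij}\p_i\log\sqrt{\det g}\;\p_ju-\frac{n-2}2\,g^{ij}\p_iu\,\p_ju\:.
$$
The right-hand side has norm $\lesssim\eps+\eps\|du\|_{X_1}+\|du\|_{X_1}^2$ in $X_2(\R^n)$, and it satisfies the corresponding Lipschitz bound. By Lemma~\ref{iso} and the contraction principle, there is a solution with $du\in X_1(\R^n)$. By (\ref{cov}), $E(g,u)=E(g,0)=0$ on $B_1$. Since $R=0$, the equation is unchanged if we replace $\mu$ by $0$ and keep $Q$. We do so, and we normalise the pair $(g,u)$ once more.

In both cases we now have (\ref{norm}) and
\begin{equation}\label{kappa}
\kappa:=\tfrac12-(n-1)\mu\ne0\:.
\end{equation}

\medskip
\noindent{\bf The conservation law.} We denote by $\err_w$ any finite sum of terms
$$
c(g)\,\p^{i_1}z\cdots\p^{i_l}z\;\p^k\Rm\:,\qquad l\ge1\:,\quad i_1,\dots,i_l\ge1\:,\quad i_1+\dots+i_l+k+2=w\:.
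$$
We denote by $\p\err_w$ any sum of first derivatives of such expressions. By Lemma~\ref{prod}, on every ball $B$,
\begin{equation}\label{err}
\|\err_w\|_{X_w(B)}+\|\p\err_w\|_{X_{w+1}(B)}\lesssim\eps\|\Rm\|_{X_2(B)}\quad(w<n)\:,\qquad
\|\err_n\|_{X_*(B)}\lesssim\eps\|\Rm\|_{X_2(B)}\:.
\end{equation}
Thus $\p\err_{n-1}$ is controlled in $X_n$, but a general $\err_n$ is not. The tensor $Q$ is an $\err_n$, as one sees by expanding all but one of the curvature factors in each term.

\begin{Prop}\label{cons}
For every ball $B_r=B_r(x)\subset B_1$,
\begin{align}
\|L^{m-1}R\|_{X_n(B_{r/2})}&\lesssim\eps\|\Rm\|_{X_2(B_r)}\:,\label{s1}\\
\|L^{m-1}S\|_{X_n(B_{r/2})}&\lesssim\|R\|_{X_2(B_r)}+\eps\|\Rm\|_{X_2(B_r)}\:,\label{s2}\\
\|L\,\Rm\|_{X_4(B_{r/2})}&\lesssim\|R\|_{X_2(B_r)}+\|S\|_{X_2(B_r)}+\eps\|\Rm\|_{X_2(B_r)}\:.\label{s3}
\end{align}
\end{Prop}
\begin{pf}
Put $Z^j_i=L^{m-2}S^j_i\in X_{n-2}$, and define
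$$
U^{kj}_i=g^{kl}\p_lZ^j_i-g^{jl}\p_lZ^k_i\:,\qquad t^j_i=\p_kU^{kj}_i\:.
$$
Since $U$ is antisymmetric in its upper indices,
\begin{equation}\label{law}
\p_jt^j_i=0\qquad\text{in }\mathcal D'\:.
\end{equation}
The contracted Bianchi identity reads $\p_kS^k_i=(\frac12-\mu)\p_iR+\err_3$. Hence
$$
\p_kZ^k_i=\big(\tfrac12-\mu\big)\,\p_iL^{m-2}R+\err_{n-1}\:.
$$
By (\ref{swap}), $\p_k(g^{jl}\p_lZ^k_i)=\p_l(g^{jl}\p_kZ^k_i)+\p\err_{n-1}$. Therefore
\begin{equation}\label{tt}
t^j_i=L^{m-1}S^j_i-\big(\tfrac12-\mu\big)\,\p_l\big(g^{jl}\p_iL^{m-2}R\big)+\p\err_{n-1}\:.
\end{equation}
Comparing with (\ref{eq}), we see that $t=E(z)+\err_n$. As $E(z)=0$ on $B_1$, it follows from (\ref{err}) that
$$
\|t\|_{X_*(B_r)}\lesssim\eps\|\Rm\|_{X_2(B_r)}\:.
$$
Thanks to (\ref{law}), Lemma~\ref{BB} improves this to
\begin{equation}\label{tgood}
\|t\|_{X_n(B_{r/2})}\lesssim\eps\|\Rm\|_{X_2(B_r)}\:.
\end{equation}
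Since $S^i_i=(1-n\mu)R$, the trace of (\ref{tt}) is $t^i_i=\kappa L^{m-1}R+\p\err_{n-1}$. With (\ref{kappa}), (\ref{err}) and (\ref{tgood}), this gives (\ref{s1}). The estimate (\ref{s2}) follows directly from (\ref{tt}).

Finally, regard $\Rm$ as a matrix-valued $2$-form $F_{ab}$. The second Bianchi identity and its contraction give
$$
\p_aF_{bc}-\p_bF_{ac}=-\p_cF_{ab}+\err_3\:,\qquad\p_k(g^{ki}F_{ic})=c(g)\,\p\Ric+\err_3\:.
$$
Apply (\ref{divcurl}) to the $1$-form $F_{\cdot c}$ and use the first identity. This yields
$$
LF_{jc}=\p_j\p_k(g^{ki}F_{ic})-\p_c\p_k(g^{ki}F_{ij})+\p\err_3\:.
$$
The second identity now gives (\ref{s3}).
\end{pf}

\begin{Prop}\label{decay}
If $\eps$ is small enough, then
\begin{equation}\label{morrey}
\|\Rm\|_{X_2(B_r(x))}\lesssim\eps\,r^{7/4}\qquad\text{for all }x\in B_{1/2}\:,\ \ r\le\tfrac12\:.
\end{equation}
\end{Prop}
\begin{pf}
For $\lambda\in(0,1)$, set
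$$
\Psi(r)=\|R\|_{X_2(B_r(x))}+\lambda\|S\|_{X_2(B_r(x))}+\lambda^2\|\Rm\|_{X_2(B_r(x))}\:.
$$
Apply Lemma~\ref{dec} on $B_{r/2}(x)$ with $w=2$, taking $k=m-1$ for $R$ and $S$, and $k=1$ for $\Rm$. Together with Proposition~\ref{cons}, it gives for $\eps\le\eps_\tau$
$$
\Psi(\tau r/2)\le\Big(C_0\tau^2+C'_\tau\big(\lambda+\eps\lambda^{-2}\big)\Big)\Psi(r)\:.
$$
Choose $\tau$ so that $C_0\tau^2\le\frac12(\tau/2)^{7/4}$. Then choose $\lambda$, and lastly $\eps$, so that the whole factor is at most $(\tau/2)^{7/4}$. The claim follows by iteration, since $\Psi(\frac12)\lesssim\eps$.
\end{pf}

\noindent{\bf The harmonic coframe.} For a $1$-form $\theta$, put
$$
\Sigma_{ij}=\p_i\theta_j+\p_iu\,\theta_j-\Gamma^k_{ij}\theta_k\:,
$$
so that $\nabla(e^u\theta)=e^u\Sigma$. The form $e^u\theta$ is closed if $\Sigma$ is symmetric, and it is co-closed for $\hat g$ if $g^{ij}\Sigma_{ij}=0$.

\begin{Prop}\label{frame}
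If $\eps$ is small enough, there are $1$-forms $\theta^1,\dots,\theta^n$ on $B_{1/4}$ whose tensors $\Sigma^a$ are symmetric and trace-free, and which have the following properties.
\begin{itemize}
\item[(i)] The matrix $G^{ab}=g^{ij}\theta^a_i\theta^b_j$ is H\"older continuous, and $|G-g_0^{-1}|\lesssim\eps$.
\item[(ii)] The matrix $\theta=(\theta^a_i)$ and its inverse lie locally in $X_0$.
\end{itemize}
\end{Prop}
\begin{pf}
{\it Existence.} Fix $a$, and write $\theta=dx^a+\vartheta$. The conditions on $\Sigma$ take the form
\begin{equation}\label{sys}
d\vartheta=-du\wedge\theta\:,\qquad\p_i(g^{ij}\vartheta_j)=-\p_ig^{ia}+\p z*\theta\:.
\end{equation}
Since $\p z$ is supported in $\overline{B_2}$, both right-hand sides are affine in $\vartheta$, with norm $\lesssim\eps+\eps\|\vartheta\|_{X_1}$ in $X_2(\R^n)$.

Let $\Pi$ be the Euclidean orthogonal projection onto closed forms. Given a $2$-form $\omega$ and a function $f$ in $X_2(\R^n)$, there is $\vartheta\in X_1(\R^n)$, depending linearly and boundedly on $(\omega,f)$, such that
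$$
d\vartheta=\Pi\omega\:,\qquad\p_i(g^{ij}\vartheta_j)=f\:.
$$
Indeed, take $d^*(dd^*+d^*d)^{-1}\omega$, formed with the Euclidean operators, and add the closed form provided by Lemma~\ref{iso}. The contraction principle now gives $\vartheta$, with $\|\vartheta\|_{X_1(\R^n)}\lesssim\eps$, which solves (\ref{sys}) with $\Pi$ applied to the first right-hand side.

The defect $D=d\theta+du\wedge\theta=(1-\Pi)(du\wedge\theta)$ is co-closed, and it satisfies $dD=-du\wedge D$. Hence
$$
\|D\|_{X_2}\lesssim\|dD\|_{X_3}\lesssim\eps\|D\|_{X_2}\:,
$$
so $D=0$. Thus (\ref{sys}) holds, and
$$
\|\theta\|_{X_1(B_1)}\lesssim1\:,\qquad\|\Sigma\|_{X_2(B_1)}\lesssim\eps\:.
$$

{\it Decay.} Below, balls are centred in $B_{1/2}$ and have radius $r\le\frac12$. From (\ref{sys}) and (\ref{divcurl}),
\begin{equation}\label{Lth}
L\theta=\p(\p z*\theta)\:.
\end{equation}
Hence $\|L\theta\|_{X_3(B_r)}\lesssim\eps\|\theta\|_{X_1(B_r)}$. Iterating Lemma~\ref{dec} with $w=k=1$, we obtain
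\begin{equation}\label{dth}
\|\theta\|_{X_1(B_r)}\lesssim r^{3/4}\:.
\end{equation}
Next, the Ricci identity for $e^u\theta$ reads
$$
\p_k\Sigma_{ij}-\p_i\Sigma_{kj}=\Rm*\theta+\p z*\Sigma\:.
$$
Since $\Sigma$ is symmetric and trace-free, a contraction shows that $\p_k(g^{ki}\Sigma_{ij})$ has the same form. By (\ref{divcurl}),
$$
L\Sigma=\p(\Rm*\theta+\p z*\Sigma)\:.
$$
By (\ref{morrey}) and (\ref{dth}), we have $\|L\Sigma\|_{X_4(B_r)}\lesssim\eps r^{5/2}+\eps\|\Sigma\|_{X_2(B_r)}$. Lemma~\ref{dec}, with $w=2$, $k=1$ and suitable $\tau$ and $\eps$, then gives
$$
\|\Sigma\|_{X_2(B_{\tau r})}\le\tau^{7/4}\|\Sigma\|_{X_2(B_r)}+C\eps r^{5/2}\:.
$$
It follows that
\begin{equation}\label{dS}
\|\Sigma\|_{X_2(B_r)}\lesssim\eps\,r^{7/4}\:.
\end{equation}

{\it Proof of (i).} The connection is metric for $\hat g$, and $G^{ab}=\hat g^{ij}(e^u\theta^a_i)(e^u\theta^b_j)$. Therefore
$$
\p_kG^{ab}=g^{ij}\big(\Sigma^a_{ki}\theta^b_j+\theta^a_i\Sigma^b_{kj}\big)\:.
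$$
By (\ref{dth}) and (\ref{dS}), $\|\p G\|_{L^{n/3}(B_r)}\lesssim\eps r^{5/2}$, so that
$$
\int_{B_r}|\p G|\lesssim\eps\,r^{n-1/2}\:.
$$
By Morrey's Dirichlet growth theorem, $[G]_{C^{1/2}(B_{1/4})}\lesssim\eps$. Moreover, $\|G-g_0^{-1}\|_{L^1(B_1)}\lesssim\eps$, by the bounds on $\vartheta$ and $\p g$. This proves (i). In particular, $\theta$ and $\theta^{-1}$ are bounded on $B_{1/4}$.

{\it Proof of (ii).} We know that $\theta\in W^{m-1,2}\cap L^\infty$. We show by induction that $\p^j\theta\in L^{n/j}_\loc$ for $1\le j\le m$. Differentiating (\ref{Lth}) $j-1$ times gives
$$
L\,\p^{j-1}\theta=\dv F_j\:,
$$
where $F_j$ is a sum of terms $c(g)\,\p^{i_1}z\cdots\p^{i_l}z\,\p^k\theta$ with $k<j$ and $i_1+\dots+i_l+k=j$. By the induction hypothesis, $F_j\in L^{n/j}_\loc$.

Suppose first that $j<m$. We use the interior estimate of Di Fazio \cite{DiF}: if the coefficients of $L$ are uniformly elliptic and in VMO, if $v\in W^{1,2}_\loc$, and if $Lv=\dv F$ with $F\in L^p_\loc$ and $2<p<\infty$, then $\p v\in L^p_\loc$. It applies to $v=\p^{j-1}\theta$, because $W^{1,n}\subset\mathrm{VMO}$.

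For $j=m$, take $v=\p^{m-2}\theta\in W^{1,n/(m-1)}_\loc$, and note that $F_{m-1}\in W^{1,2}_\loc$. The difference quotients of $v$ satisfy
$$
L(\delta_hv)=\dv\big(\delta_hF_{m-1}-\delta_hg^{-1}\,\p v(\cdot+h)\big)\:.
$$
The field in brackets is bounded in $L^2_\loc$, since $\frac1n+\frac{m-1}n=\frac12$. Caccioppoli's inequality gives $v\in W^{2,2}_\loc$.

Hence $\theta\in X_0$ locally. As $\theta^{-1}$ is bounded, the same holds for $\theta^{-1}$.
\end{pf}

\noindent{\bf The chart.} Since $u\in W^{1,n}$, Trudinger's inequality gives $e^{\pm u}\in L^p_\loc$ for all $p<\infty$. The forms $e^u\theta^a$ are closed, so there is a map $y$ on $B_{1/4}$ with
$$
Dy=e^u\theta\:.
$$
It lies locally in $W^{m+1,p}$ for all $p<2$, and hence in $X_0$. If $u=0$, it lies locally in $W^{m+1,2}$.

For a ball $B$, let $A_B=e^{u_B}\theta_B$, where the subscripts on the right denote means. Both $u$ and $\theta$ lie in $W^{1,n}$, and $\theta^{-1}$ is bounded. So the inequalities of Poincar\'e and Trudinger give
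\begin{equation}\label{aff}
\Big(\frac1{|B|}\int_B|Dy-A_B|^{2n}\Big)^{1/2n}=o(1)\,|A_B|\:,\qquad|A_B|\,|A_B^{-1}|\lesssim1\:,
\end{equation}
as the radius of $B$ tends to $0$, uniformly on compact sets. Given nearby points $x\ne x'$, apply Morrey's inequality to $y-A_B$ on $B=B_{2|x-x'|}(x)$. We find
$$
|y(x)-y(x')-A_B(x-x')|=o(1)\,|A_B|\,|x-x'|\:.
$$
Thus $y$ is injective on a small ball $\Omega'$ about the origin, and it is bi-Lipschitz there if $u=0$.

The function $\det\theta$ lies in $W^{1,n}$ and stays away from $0$, so it has a constant sign. Since $|Dy|^n$ and $|\det Dy|$ are both comparable to $e^{nu}$, the map $y$ is a quasiconformal homeomorphism onto an open set $V$. Consequently $y^{-1}$ is locally H\"older continuous and of class $W^{1,n}_\loc$. Both maps preserve null sets and obey the change of variables formula \cite{Vai}.

Define a continuous metric $\gamma$ on $V$ by $\gamma^{ab}\circ y=G^{ab}$. Then $\hat g=y^*\gamma$. If $f\in W^{1,p}(\Omega')$ with $p>1$, then $f\circ y^{-1}\in W^{1,1}_\loc(V)$ and
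\begin{equation}\label{chain}
\p_a(f\circ y^{-1})\circ y=e^{-u}(\theta^{-1})^i_a\,\p_if\:.
\end{equation}
Indeed, this holds for smooth $f$. It passes to the limit because $|(Dy)^{-1}|\,|\det Dy|\lesssim e^{(n-1)u}\in L^{p'}$.

By induction, (\ref{chain}) gives
$$
(\p^j\gamma)\circ y=e^{-ju}f_j\quad\text{with}\quad f_j\in X_j\:,\qquad0\le j\le m\:,
$$
where $f_{j+1}=\theta^{-1}(\p f_j-jf_j\,\p u)$. The Jacobian cancels the exponential:
$$
\int_V|\p^j\gamma|^{n/j}\,dy\lesssim\int_{\Omega'}|f_j|^{n/j}\,dx<\infty\qquad(1\le j\le m)\:.
$$
Hence $\gamma$ is admissible.

\medskip
We now transfer the equation to $\gamma$. By (\ref{chain}) and the Leibniz rule, the weak derivatives of $\hat g=y^*\gamma$ up to order $m$ are given almost everywhere by the classical formulas. These involve the derivatives of $y$ up to order $m+1$ and those of $\gamma$ up to order $m$. The Leibniz rule applies because a factor carrying $j$ derivatives of $Dy$ or of $\gamma$ lies in $L^p$ for all $p<n/j$, and the total order is at most $m<n$.

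Tensoriality is an algebraic identity between these derivatives at a point. It therefore holds almost everywhere for $\Rm,\dots,\nabla^{m-2}\Rm$ and for $\nabla dy^a$. It also holds for $\nabla^kh$, $k\le m$, when $h\in C_c^\infty(V)$.

The pull-back of a field of endomorphisms $h\in C_c^\infty(V)$ is $\theta^{-1}(h\circ y)\theta$. It lies in $X_0$ and has compact support, so it may be used in (\ref{weak2}). Changing variables, we conclude that $\gamma$ is a weak solution of (\ref{eq}), with $\kappa\ne0$. The coordinates of $V$ are harmonic for $\gamma$, since the $\Sigma^a$ are trace-free. In the case of Theorem~\ref{Thob}, $\gamma$ is also scalar-flat.

\medskip
\noindent{\bf Analyticity.} From now on, $L$ and all curvatures refer to $\gamma$. We work in a compact subset of $V$, and constants may depend on $\gamma$.

The Riemannian norms $\|\nabla^i\Ric\|_{L^{n/(i+2)}}$, $0\le i\le m-2$, are preserved by $y$. On the side of $\hat g$, the powers of $e^u$ cancel in them. So (\ref{morrey}) and the H\"older continuity of $y^{-1}$ give
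$$
\|\Ric\|_{X_2(B_r)}\lesssim r^\beta\qquad\text{for some }\beta\in(0,\tfrac12]\:.
$$
In harmonic coordinates,
\begin{equation}\label{harm}
L\gamma=-2\,\Ric+\p\gamma*\p\gamma\:.
\end{equation}
Differentiating once, we find $\|L\,\p\gamma\|_{X_3(B_r)}\lesssim r^\beta+\|\p\gamma\|^2_{X_1(B_r)}$. The norm $\|\p\gamma\|_{X_1(B_r)}$ tends to $0$ with $r$, uniformly in the centre. We may thus iterate Lemma~\ref{dec} with $w=k=1$, which yields
\begin{equation}\label{mor2}
\|\p\gamma\|_{X_1(B_r)}\lesssim r^\beta\:.
\end{equation}

Insert (\ref{harm}) into (\ref{eq}). Then use (\ref{move}) to move outside each product the derivatives in excess of $m$. We obtain
\begin{equation}\label{final}
\sum_{|\alpha|=|\alpha'|=m}\p^\alpha\big(a_{\alpha\alpha'}(\gamma)\,\p^{\alpha'}\gamma\big)=\sum_{j=0}^{m-1}\p^jN_j\:.
\end{equation}
Here $N_j$ is a sum of terms $c(\gamma)\,\p^{i_1}\gamma\cdots\p^{i_l}\gamma$ with
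$$
l\ge2\:,\qquad1\le i_1,\dots,i_l\le m\:,\qquad i_1+\dots+i_l=n-j\:.
$$
Up to a nonzero constant, the symbol of the left-hand side is
$$
h\longmapsto|\xi|^{n-2}\Big(|\xi|^2h-\big((\tfrac12-\mu)\,\xi\otimes\xi+\mu|\xi|^2\gamma\big)\tr h\Big)\:,
$$
with norms and traces taken for $\gamma$. The trace of the image of $h$ is $\kappa|\xi|^n\tr h$. So the symbol is invertible for $\xi\ne0$, by (\ref{kappa}).

The coefficients in (\ref{final}) are continuous. Freezing them and applying Calder\'on--Zygmund theory gives the standard implication: if the right-hand side lies in $W^{-m,q}_\loc$ with $2\le q<\infty$, then $\gamma\in W^{m,q}_\loc$.

We recall the estimate of Adams \cite{Ada} for the Riesz potential $I_k$. Let $f$ have compact support, and suppose that $\int_{B_r}|f|^p\lesssim r^\nu$ on all balls, where $p\ge1$ and $0<kp<n-\nu$. Then
$$
I_kf\in L^q_\loc\qquad\text{whenever}\qquad\frac1q>\frac1p-\frac k{n-\nu}\:.
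$$
By (\ref{mor2}), a cut-off of $N_j$ satisfies the hypothesis with $p=\frac n{n-j}$, $k=m-j$ and $\nu=2\beta$. Since
$$
\frac{n-j}n-\frac{m-j}{n-\nu}<\frac12\:,
$$
we get $\p^jN_j\in W^{-m,q}_\loc$ for some $q>2$. Hence $\gamma\in W^{m,q}_\loc$.

The problem is now subcritical. Write $\frac1q=\frac12-\sigma$. Then $\p^i\gamma\in L^p_\loc$ for all finite $p$ with $\frac1p>\frac in-\sigma$. By the inequalities of H\"older and Sobolev, a term of $\p^jN_j$ lies in $W^{-m,q'}_\loc$ for all finite $q'\ge2$ with
$$
\frac1{q'}>\frac12-\sum_{s=1}^l\min\Big\{\frac{i_s}n,\sigma\Big\}\:.
$$
If every $i_s$ is less than $n\sigma$, the sum equals $\frac{n-j}n>\frac12$. Otherwise it is at least $\sigma+\min\{\sigma,\frac1n\}$, because $l\ge2$. Repeating this step, we find $\gamma\in W^{m,q}_\loc$ for every $q<\infty$.

Next suppose that $\gamma\in W^{k,q}_\loc$ for all $q<\infty$, with $k\ge m$. Differentiate (\ref{final}) $k-m$ times and take a difference quotient. Since $j\le m-1$, the resulting right-hand side is bounded in $W^{-m,q}_\loc$. Thus $\gamma\in W^{k+1,q}_\loc$.

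It follows that $\gamma$ is a smooth solution of an analytic elliptic system. By Morrey's theorem \cite{Mor}, it is real-analytic. In the case of Theorem~\ref{Thob} it is scalar-flat, so the equation with $\mu=0$ is again $\Ob=0$. This proves Theorems~\ref{Thob} and~\ref{Thgen}.\hfill$\blacksquare$

\subsection{Closed manifolds: proof of Theorem~\ref{Thglob}}\label{secglob}

Cover $M$ by finitely many charts $y_\alpha$ as in Theorem~\ref{Thob}, with metrics $\gamma_\alpha$ and functions $u_\alpha$. Each transition map is a homeomorphism of class $W^{1,n}_\loc$ which is conformal almost everywhere for two smooth metrics. Such a map is a smooth diffeomorphism \cite{Fer,LS1}.

The charts therefore define a smooth manifold $M'$ with the same underlying space as $M$. A partition of unity gives a smooth metric $\gamma'$ on $M'$ which is conformal to each $\gamma_\alpha$. The identity map $F:M\to M'$ is quasiconformal, and $F^*\gamma'=e^{2u}g$. Here $u-u_\alpha$ is a smooth function of $y_\alpha\in X_0$, so $u\in W^{m,2}(M)$. In the setting of Theorem~\ref{Thgen}, the transition maps are isometries, the $\gamma_\alpha$ patch together, and $u=0$.

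It remains to show that $M'$ is diffeomorphic to $M$. Embed $M'$ smoothly in $\R^N$. In a smooth chart of $M$, we have $F=\psi\circ y_\alpha$ with $\psi$ a smooth embedding. So (\ref{aff}) holds for $DF$ on balls $B$ centred at $x$, with $A_B$ replaced by
$$
A=D\psi(y_\alpha(x))\,A_B\:.
$$
This linear map has bounded distortion, and its image is $T_{F(x)}M'$.

Take a finite smooth atlas of $M$ and a subordinate partition of unity $(\chi_i)$. Let $F_{i,\delta}$ be the mollification of $F$ at scale $\delta$ in the $i$-th chart, and put $F_\delta=\sum_i\chi_iF_{i,\delta}$. Fix $x$, and let $B=B_{C\delta}(x)$ contain all the sets over which the mollifications at $x$ are averaged. By (\ref{aff}) and Morrey's inequality, uniformly in $x$,
$$
DF_{i,\delta}(x)=A+o(|A|)\:,\qquad|F_{i,\delta}(x)-F(x)|\lesssim\delta|A|\:.
$$
Since $\sum_id\chi_i=0$, it follows that $DF_\delta(x)=A+o(|A|)$.

Let $\pi$ be the nearest-point projection onto $M'$. As $F_\delta\to F$ uniformly, the map $H=\pi\circ F_\delta$ is well defined for small $\delta$, and $DH(x)=A+o(|A|)$. Hence $H$ is a local diffeomorphism between closed manifolds, and thus a covering map. It is homotopic to the homeomorphism $F$, so it is a diffeomorphism. The theorem follows with $\Phi=H^{-1}\circ F$ and $\gamma=H^*\gamma'$.\hfill$\blacksquare$

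\subsection{Removable singularities: proof of Corollary~\ref{Corem}}

By assumption, there are $\varphi_k\in C_c^\infty(\R^n)$ with $\varphi_k\ge1$ near $K$ and $\varphi_k\to0$ in $W^{m,2}$. Let $T:\R\to[0,1]$ be smooth, with $T=0$ on $(-\infty,0]$ and $T=1$ on $[1,\infty)$. Put $\eta_k=T(\varphi_k)$.

By the chain rule and the Sobolev inequality, $\p^j\eta_k\to0$ in $L^{n/j}$ for $1\le j\le m$. Along a subsequence, $\eta_k\to0$ boundedly almost everywhere. For $h\in C_c^\infty(\Omega)$, the right-hand side of (\ref{weak}) vanishes on $(1-\eta_k)h$. By H\"older's inequality and dominated convergence, it tends to $0$ on $\eta_kh$. So it vanishes on $h$.\hfill$\blacksquare$

\appendix
\section{Appendix}

\subsection{Notational Conventions}\label{nota}

Throughout, $n=2m\ge4$, repeated indices are summed, and $\Delta=\nabla^k\nabla_k$. The symbols $\p$ and $\dv$ denote Euclidean derivatives, and Sobolev norms of tensors are taken componentwise. We write $c(g)$ for any smooth function of the positive matrix $g$. We write $A*B$ for any bilinear expression in $A$ and $B$ with such coefficients.

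A {\it natural tensor of weight $w$} is a linear combination of contractions of
$$
\nabla^{a_1}\Rm\otimes\dots\otimes\nabla^{a_l}\Rm\:,\qquad(a_1+2)+\dots+(a_l+2)=w\:,
$$
with copies of the metric and of its inverse. Each of its terms contains $w$ derivatives of the metric in total.

We use two elementary identities. For functions $a$ and $Z$,
\begin{equation}\label{swap}
\p_k(a\,\p_lZ)-\p_l(a\,\p_kZ)=\p_l(\p_ka\;Z)-\p_k(\p_la\;Z)\:.
\end{equation}
For a $1$-form $v$,
\begin{equation}\label{divcurl}
Lv_j=\p_k\big(g^{ki}(\p_iv_j-\p_jv_i)\big)+\p_j\p_k(g^{ki}v_i)-\p_k(\p_jg^{ki}\;v_i)\:.
\end{equation}

\subsection{Critical Sobolev spaces}\label{spaces}

Let $B$ be a ball or $\R^n$. We define $X_w(B)$ by the norms
\begin{align*}
\|f\|_{X_w(B)}&=\sum_{j=0}^{m-w}\|\p^jf\|_{L^{n/(w+j)}(B)}&&(1\le w\le m)\:,\\
\|f\|_{X_w(B)}&=\inf\Big\{\|F\|_{L^2(B)}\::\:f=\sum_{|\alpha|=w-m}\p^\alpha F_\alpha\Big\}&&(m<w\le n)\:.
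\end{align*}
On a ball this is $W^{m-w,2}(B)$, and on $\R^n$ it is the homogeneous space $\dot H^{m-w}$. We also set
$$
\|f\|_{X_0}=\|f\|_{L^\infty}+\|\p f\|_{X_1}\:,\qquad X_*=L^1+X_n\:,
$$
the latter with the usual norm of a sum.

The $X_w$-norm is invariant under $f\mapsto r^wf(r\,\cdot)$, and $\p$ maps $X_w$ to $X_{w+1}$. By the dual Sobolev inequality, $L^{n/w}\subset X_w$ for $m\le w<n$.

We say that $f_k\to f$ in $X_0$ if $f_k\to f$ boundedly almost everywhere and $\p f_k\to\p f$ in $X_1$. In this sense, the mollifications of an admissible metric converge locally, along a subsequence, and so do the functions $c(g)$.

\begin{Lm}\label{prod}
Multiplication extends to bounded bilinear maps
$$
X_v\times X_w\to X_{v+w}\ \ (v+w<n)\:,\qquad X_v\times X_w\to X_*\ \ (v+w=n)\:,\qquad X_0\times X_*\to X_*\:.
$$
Their norms depend only on $n$. They are sequentially continuous, with convergence in $X_0$ understood as above.
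\end{Lm}
\begin{pf}
We may assume $v\le w$, so that $v\le m$. If $w\le m$, use the Leibniz rule, H\"older's inequality and the embedding of $L^{n/(v+w)}$ just recalled.

If $w>m$, write an element of $X_w$ as a sum of terms $\p^\alpha F$ with $F\in L^2$ and $|\alpha|=w-m$. Then use
\begin{equation}\label{move}
f\,\p^\alpha F=\sum_{\alpha'\le\alpha}(-1)^{|\alpha-\alpha'|}\binom{\alpha}{\alpha'}\,\p^{\alpha'}\big(\p^{\alpha-\alpha'}f\;F\big)\:.
\end{equation}
Since $|\alpha|\le m-v$, the product in brackets lies in $L^{n/k}$, where $k=v+w-|\alpha'|\ge m$. If $k<n$, the corresponding term lies in $X_{v+w}$. If $k=n$, then $\alpha'=0$ and the term lies in $L^1$.

The third map is bounded because $X_0$ also preserves $L^1$. Continuity follows from H\"older's inequality and dominated convergence. Approximating $f$ by smooth functions shows that (\ref{move}) does not depend on the choice of the $F$'s.
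\end{pf}

The next lemma is a local form of the inequality of \cite{Maz,Mir}. We include the short proof.

\begin{Lm}\label{BB}
If $t\in X_*(B_r)$ is a vector field with $\dv t=0$, then
$$
\|t\|_{X_n(B_{r/2})}\lesssim\|t\|_{X_*(B_r)}\:.
$$
\end{Lm}
\begin{pf}
We first show that every vector field $f\in L^1(\R^n)$ satisfies
\begin{equation}\label{mazya}
\|f\|_{H^{-m}}\lesssim\|f\|_{L^1}+\|\dv f\|_{H^{-m-1}}\:.
\end{equation}
Choose a radial function $\psi\ge0$ in $C_c^\infty(\R^n\setminus\{0\})$ with $\sum_{l\ge0}\psi(2^{-l}\xi)=1$ for $|\xi|\ge1$. Let $K$ be the inverse Fourier transform of the matrix
$$
\psi(\xi)\,|\xi|^{-n-2}\big(|\xi|^2\,\mathrm{Id}-n\,\xi\otimes\xi\big)\:.
$$
This matrix has mean zero on spheres, so $K$ is a Schwartz function with $K(0)=0$. Hence $\sum_l|K(2^lx)|$ is bounded on $\R^n$. By Plancherel's formula, for every $N$,
$$
\int\sum_{l=0}^N\psi(2^{-l}\xi)\Big(\frac{|\hat f|^2}{|\xi|^n}-n\frac{|\xi\cdot\hat f|^2}{|\xi|^{n+2}}\Big)d\xi
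=c_n\iint\sum_{l=0}^Nf(x)\cdot K\big(2^l(x-x')\big)f(x')\,dx\,dx'\lesssim\|f\|^2_{L^1}\:.
$$
Let $N\to\infty$, and use $|\hat f|\lesssim\|f\|_{L^1}$ for $|\xi|\le1$. This gives (\ref{mazya}).

By scaling, we may take $r=1$. Write $t=f+h$ with $f\in L^1$ and $h\in X_n$. Let $\eta\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$. Then $\eta h\in H^{-m}(\R^n)$, and
$$
\dv(\eta f)=\p\eta\cdot f+\p\eta\cdot h-\dv(\eta h)\:.
$$
Since $L^1\subset H^{-m-1}$, the right-hand side has norm $\lesssim\|f\|_{L^1}+\|h\|_{X_n}$ in $H^{-m-1}$. It remains to apply (\ref{mazya}) to $\eta f$.
\end{pf}

\subsection{Elliptic estimates}

In this section, $\Lambda^{-1}\delta\le g\le\Lambda\delta$, and constants depend on $n$ and $\Lambda$. We do not assume that $g$ is uniformly close to a constant matrix.

\begin{Lm}\label{iso}
There is $\eps_1>0$ with the following property. If $\|\p g\|_{X_1(\R^n)}\le\eps_1$ and $1\le w\le n-1$, then the map
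$$
\omega\longmapsto\p_i(g^{ij}\omega_j)
$$
is an isomorphism from the closed $1$-forms in $X_w(\R^n)$ onto $X_{w+1}(\R^n)$, with uniformly bounded inverse.
\end{Lm}
\begin{pf}
Put $s=m-w$, so that $|s|\le m-1$. Let $\mathcal G^s$ be the space of closed $1$-forms in $\dot H^s$, and let $\Pi$ be the orthogonal projection onto it. The map $\dv:\mathcal G^s\to\dot H^{s-1}$ is an isomorphism, and $\dv=\dv\circ\,\Pi$. So it suffices to invert $T=\Pi g^{-1}$ on $\mathcal G^s$. This operator is bounded by Lemma~\ref{prod}.

For $s\ge0$, the Leibniz rule and the inequalities of H\"older and Sobolev give
$$
\int\p^s(T\omega)\cdot\p^s\omega=\int\p^s(g^{-1}\omega)\cdot\p^s\omega\ge(\Lambda^{-1}-C\eps_1)\|\p^s\omega\|^2_{L^2}\:.
$$
The Lax--Milgram lemma then applies. For $s<0$, the operator $T$ on $\mathcal G^s$ is the adjoint, for the $L^2$ pairing, of $T$ on $\mathcal G^{-s}$.
\end{pf}

\begin{Lm}\label{dec}
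Let $w\in\{1,2\}$ and $k\ge1$ satisfy $w+2k\le n$. There is a constant $C_0$ with the following property. For each $\tau\in(0,\frac14]$ there exist $\eps_\tau>0$ and $C_\tau$ such that, if $\|\p g\|_{X_1(B_r)}\le\eps_\tau$ and $v\in X_w(B_r)$, then
$$
\|v\|_{X_w(B_{\tau r})}\le C_0\tau^w\|v\|_{X_w(B_r)}+C_\tau\|L^kv\|_{X_{w+2k}(B_r)}\:.
$$
\end{Lm}
\begin{pf}
Take $r=1$. If $g$ is constant and $L^kv=0$, interior estimates bound the derivatives of $v$ on $B_{1/2}$ by $\|v\|_{X_w(B_1)}$. So there is $C_0$ such that, in this case,
\begin{equation}\label{const}
\|v\|_{X_w(B_\tau)}\le\tfrac12C_0\tau^w\|v\|_{X_w(B_1)}\:.
\end{equation}

Suppose that the lemma fails for this $C_0$ and some $\tau$. Then there are metrics $g_\nu$ and functions $v_\nu$ with
$$
\|\p g_\nu\|_{X_1(B_1)}\to0\:,\quad\|v_\nu\|_{X_w(B_1)}=1\:,\quad\|L_\nu^kv_\nu\|_{X_{w+2k}(B_1)}\to0\:,\quad\|v_\nu\|_{X_w(B_\tau)}>C_0\tau^w\:.
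$$
Along a subsequence, $g_\nu$ converges in $X_0$ to a constant matrix $g_\infty$. Also, for $0\le j\le k$, the distributions $v_\nu^j=L_\nu^jv_\nu$ converge weakly in $X_{w+2j}$ to some $v^j$, with $v^k=0$.

For a test function $\varphi$, we have $g_\nu^{-1}\p\varphi\to g_\infty^{-1}\p\varphi$ in $W^{m,2}_0$. Hence $L_\infty v^j=v^{j+1}$. In particular, each $v^j$ is smooth, and $v^0$ satisfies (\ref{const}).

We claim that $v^j_\nu\to v^j$ strongly in $X_{w+2j}$, locally in $B_1$. For $j=0$, this contradicts (\ref{const}). The claim is true for $j=k$. Assume it for $j+1$, and put $w'=w+2j$ and $\zeta_\nu=v_\nu^j-v^j$. As $v^j$ is smooth,
$$
L_\nu\zeta_\nu=v_\nu^{j+1}-L_\nu v^j\longrightarrow0\qquad\text{locally in }X_{w'+2}\:.
$$
Let $\eta\in C_c^\infty(B_1)$. The commutator
$$
[L_\nu,\eta]\zeta_\nu=\p_i\big(g_\nu^{il}\,\p_l\eta\;\zeta_\nu\big)+g_\nu^{il}\,\p_i\eta\;\p_l\zeta_\nu
$$
is bounded in $X_{w'+1}$, has fixed compact support, and tends to $0$ as a distribution. By Rellich's theorem it tends to $0$ in $X_{w'+2}$. Hence so does $L_\nu(\eta\zeta_\nu)$.

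This convergence also holds in $X_{w'+2}(\R^n)$, because the supports are fixed. When $w'+2=n$, we use in addition that $L_\nu(\eta\zeta_\nu)$ has mean zero.

Finally, extend $g_\nu$ to $\R^n$ as $\chi g_\nu+(1-\chi)g_\infty$, with $\chi\in C_c^\infty(B_1,[0,1])$ equal to $1$ near the support of $\eta$. For large $\nu$, Lemma~\ref{iso} applies to the closed form $d(\eta\zeta_\nu)\in X_{w'+1}(\R^n)$. It shows that $\eta\zeta_\nu\to0$ in $X_{w'}$, which proves the claim.
\end{pf}

\end{document}
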